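\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\la}{\mathfrak{a}}
\newcommand{\lr}{\mathfrak{r}}
\newcommand{\lv}{\mathfrak{l}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\e}{\epsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\begin{document}
\title{Large scale geometry of the Levi decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the noncompact Levi factor of a connected unimodular Lie group is a quasi-isometry invariant. We also classify, up to quasi-isometry, perfect linear Lie groups without compact factors and connected linear Lie groups with property (T). The main tool is a vanishing theorem for cohomology with $L^p$ coefficients in degree equal to the real rank.
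\end{abstract}

\section{Introduction}

The \emph{Levi factor} of a connected Lie group $G$ is the quotient of its Lie algebra by the radical. We write $\lv(G)$ for the sum of the noncompact simple ideals of the Levi factor. In this paper we recover $\lv(G)$ from the large scale geometry of $G$.

\begin{thm}\label{levi}
If $G_1$ and $G_2$ are quasi-isometric connected unimodular Lie groups, then $\lv(G_1)\simeq\lv(G_2)$.
\end{thm}

\noindent A group that contains a lattice is unimodular, so Theorem \ref{levi} applies to all cocompact lattices in connected Lie groups. Unimodularity cannot be dropped, since $SL_2(\R)$ is quasi-isometric to a solvable subgroup.

Call a group $G=R\rtimes L$ \emph{standard} if $R$ is a simply connected unimodular solvable Lie group and $L$ is a connected semisimple Lie group with finite center and no compact factors. Every connected unimodular Lie group is quasi-isometric to a standard one (Lemma \ref{model}). For perfect groups we recover the whole Lie algebra.

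\begin{thm}\label{perfect}
Let $G_1$ and $G_2$ be standard groups, with $G_1$ perfect. Then $G_1$ and $G_2$ are quasi-isometric if and only if their Lie algebras are isomorphic.
\end{thm}

\noindent Every connected perfect linear Lie group whose Levi factor has no compact ideal is standard. Its radical is nilpotent, of arbitrary class, and Theorem \ref{perfect} determines both this radical and the action of $L$ on it. Pansu's theorem \cite{P}, applied to the radical alone, would only give the associated graded algebra.

\begin{cor}\label{kazhdan}
Property (T) is a quasi-isometry invariant among connected unimodular Lie groups whose Levi subgroups have finite center, and hence among their cocompact lattices. Two such groups with property (T) are quasi-isometric if and only if their standard models have isomorphic Lie algebras.
\end{cor}

\noindent The condition on the center holds for linear groups. It is needed, because the usual example showing that property (T) is not a quasi-isometry invariant comes from a simple Lie group with infinite center \cite[Section 3.6]{BHV}.

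The quasi-isometric study of Lie groups and their lattices has mostly treated the two halves of the Levi decomposition separately. Semisimple groups were classified by Mostow \cite{M}, Pansu \cite{P} and Kleiner-Leeb \cite{KL1}; see also Eskin-Farb \cite{EF}. On the solvable side, Eskin-Fisher-Whyte \cite{EFW}, Peng \cite{Pe} and Dymarz \cite{D} proved rigidity for large families of polycyclic groups, and a recent preprint \cite{O} proves that the class of virtually polycyclic groups is quasi-isometrically rigid. The closest earlier result on mixed groups is due to Kleiner-Leeb \cite{KL2}, who treat the direct product of a nilpotent group and a symmetric space. When $L$ acts nontrivially on $R$, the cosets of $R$ can be exponentially distorted and the product structure is lost. Cornulier \cite{C2} has conjectured that quasi-isometric completely solvable Lie groups are isomorphic. Theorem \ref{perfect} confirms this for the cocompact solvable subgroups $RAN$ of perfect standard groups.

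Our main technical result is the following. The terms are defined in Section \ref{tempered}.

\begin{thm}\label{vanish}
Let $G=R\rtimes L$ be standard, with $L$ of real rank $r\ge1$, and let $G$ have a tempered action on a measure space $\Omega$. Let $1<p<\infty$. Let $\omega$ be a smooth $k$-cocycle with values in $L^p(\Omega)$ and $\zeta$ a smooth $k$-cycle with values in the dual space. If $k<r$, or if $k=r$ and $R$ fixes no nonzero vector of $L^p(\Omega)$, then $\langle\omega,\zeta\rangle=0$.
\end{thm}

\noindent For $\R^2\rtimes SL_2(\R)$ this is a form of relative property (T). For semisimple groups, vanishing below the rank is studied by Bader-Sauer \cite{BS}. The case that matters here is $k=r$.

\head{Geometry.} The symmetric space of $L_2$ has nonzero $L^p$-cohomology in degree equal to its rank when $p$ is large \cite{BR}. A quasi-isometry $G_1\to G_2$ pulls such a class back to $G_1$. The class is concentrated near one coset of $R_2$, while Theorem \ref{vanish} forces it to be invariant under $R_1$. So the two families of cosets must match at typical points.

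To make sense of ``typical'' we use Gromov's topological coupling, as do Shalom \cite{Sh} and Sauer \cite{Sa} for amenable groups. For our groups their invariant probability measure need not exist. Dividing the coupling by $R_2$ alone gives an infinite invariant measure, and this is enough.

\head{Proof outline.} We prove Theorem \ref{vanish} in Section \ref{provevanish}. We first show that a class of degree $r$ is detected by its integrals over flats, and then that these integrals are $R$-invariant. Summing matrix coefficients along a flat goes back to Katok-Spatzier \cite{KS}, and the second step uses an averaging estimate of the kind found in Lafforgue \cite{La}. In Section \ref{applevi} we prove Theorem \ref{levi}. In Section \ref{appperfect} we show that the induced map of radicals is close to a polynomial, and deduce Theorem \ref{perfect}. This step is a nilpotent analogue of the pattern rigidity arguments of \cite{Sc,MSW}.

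Our results are classification theorems. We do not prove that every quasi-isometry coarsely preserves the cosets of the radical, and we do not describe all finitely generated groups quasi-isometric to $G$.

\section{Preliminaries}

\subsection{Standard definitions.}

Lie groups carry left invariant Riemannian metrics, and $|x|=d(e,x)$. The letters $C,c,\delta,\e$ denote positive constants that may change from line to line.

\head{Standard groups.} For $G=R\rtimes L$ we fix an Iwasawa decomposition $L=KAN$ and a minimal parabolic subgroup $P\supset AN$. We put $r=\dim A$ and $X=L/K$, with base point $o$. Let $\pi:G\to X$ be the projection. The subgroup $S=RAN$ is cocompact, solvable and contractible. The group $G$ is unimodular, and $L$ preserves Haar measure on $R$.

\begin{lemma}\label{model}
Every connected unimodular Lie group $G$ is quasi-isometric to a standard group $G'$ with $\lv(G')=\lv(G)$. If the Levi subgroups of $G$ have finite center, then $G$ has property (T) if and only if $G'$ does.
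\end{lemma}
\begin{proof}
Let $L_0$ be a connected subgroup of $G$ with Lie algebra $\lv(G)$. Its center has a finite index subgroup $Z\simeq\Z^k$ that is central in $G$. Put $L=L_0/Z$ and $G^*=(G\times\R^k)/Z$, with $Z$ embedded antidiagonally. Then $G$ is cocompact in $G^*$, and the quotient of $G^*$ by its radical $R^*$ has finite center. So $R^*\rtimes AN$ is cocompact both in $G^*$ and in $R^*\rtimes L$.

Divide $R^*$ by the maximal compact subgroup of its nilradical. The quotient of $R^*$ by its nilradical is $\R^a\times T^b$, and $L$ acts trivially on it. Let $R$ be the preimage of $\R^a$, and put $G'=R\rtimes L$.

If $k=0$, then $R^*\rtimes L\to G$ has finite kernel and closed normal cocompact image. In that case each step above preserves property (T) in both directions.
\end{proof}

\head{Quasi-isometries of symmetric spaces.} Let $g:X_1\to X_2$ be a quasi-isometry. By \cite[Section 1.1]{KL1}, $L_1$ and $L_2$ are locally isomorphic, and $g$ is at bounded distance from a product of quasi-isometries of irreducible factors. On the factors of higher rank these are homotheties. Together with the Morse lemma in rank one, this gives a homeomorphism $\partial g:L_1/P_1\to L_2/P_2$ with the following property.

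Fix a regular dominant $H\in\la_1$. Suppose that $g(o)=o$ and $k'P_2=\partial g(kP_1)$, where $k\in K_1$ and $k'\in K_2$. Then for $t\ge0$ there is $a_t\in A_2$ with
\begin{equation}\label{ray}
d\big(g(k\exp(tH)o),\,k'a_to\big)\le C,\qquad \alpha(\log a_t)\ge ct\ \text{ for all simple roots }\alpha .
\end{equation}
If the quasi-isometry constants are fixed, then $C,c$ are uniform and $\partial g$ stays in a compact set of homeomorphisms.

\head{Exponential radical.} The exponential radical of $S$ is the smallest closed connected normal subgroup whose quotient has polynomial growth. Its elements satisfy
\begin{equation}\label{dist}
1+|u|\asymp\log(2+\|\log u\|),
\end{equation}
and its codimension is a quasi-isometry invariant \cite{Os,C1}.

If $G$ is perfect, then $R$ is nilpotent and $\lr/[\lr,\lr]$ has no nonzero $L$-fixed vector. The weight spaces of $A$ with nonzero weight then generate the Lie algebra of $RN$. So $RN$ is the exponential radical, and its codimension is $r$.

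\subsection{Tempered actions.}\label{tempered}

A measure preserving action of $G$ on a $\sigma$-finite space $(\Omega,m)$ is \emph{tempered} if $L^2(\Omega)$, restricted to $L$, is weakly contained in the regular representation. Put $E=L^p(\Omega)$ and let $E'$ be its dual. We write $(xu)(y)=u(x^{-1}y)$. We use the same notation for the action of the enveloping algebra $U(\g)$ and of functions $\eta\in C_c^\infty(G)$.

Let $E^\infty$ be the space of smooth vectors. A \emph{Sobolev norm} on it is a finite sum of terms $\|Du\|$ with $D\in U(\g)$. For compact $B\subset G$, the norm of $\sup_{x\in B}|xu|$ is bounded by a Sobolev norm of $u$. In particular a smooth vector is dominated by a $K$-invariant one.

\begin{lemma}\label{decay}
If $u\in E$ and $u'\in E'$ are $K$-invariant and $a\in A$, then $|\langle au,u'\rangle|\le Ce^{-\delta|a|}\|u\|\|u'\|$. The constants depend only on $L$ and $p$.
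\end{lemma}
\begin{proof}
For $p=2$ this is the bound by Harish-Chandra's function \cite{CHH}. The operator given by the uniform measure on $KaK$ is a contraction on $L^1$ and on $L^\infty$, so we can interpolate.
\end{proof}

\noindent By domination, the same bound holds for smooth vectors, with Sobolev norms. Likewise $\|\eta au\|\le C_\eta e^{-\delta|a|}\|u\|$ for $K$-invariant $u$.

\head{Cocycles and cycles.} A \emph{smooth cochain} is an element of the Chevalley-Eilenberg complex $\mathrm{Hom}(\Lambda^k\g,E^\infty)$. A \emph{smooth cycle} is an element $\zeta=\sum u'_i\otimes Y_i$ of $E'^\infty\otimes\Lambda^k\g$ that vanishes on all coboundaries.

\subsection{A closed form on $X$.}

We need an explicit version of the class found by Bourdon-R\'emy \cite{BR}.

\begin{lemma}\label{form}
There is a closed $r$-form $\omega_0$ on $X$ such that $\int_{Ao}\omega_0\ne0$, and such that $\omega_0$ and each of its covariant derivatives is $O(e^{-\delta d(\cdot,o)})$, with one fixed $\delta$.
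\end{lemma}
\begin{proof}
Write $X=NAo$ and put $t_i=-\alpha_i(\log a)$, where the $\alpha_i$ are the simple roots. A left invariant form on $N$ of weight $\sum n_i\alpha_i$ has norm proportional to $e^{-\sum n_it_i}$ at $nao$. For $J\subset\{1,\dots,r\}$ let $\mathcal B_J$ be the $C_c^\infty(N)$-span of the invariant forms with $\{i:n_i>0\}=J$.

Let $\chi$ be a smooth function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $\chi_I=\prod_{i\in I}\chi(t_i)\bigwedge_{j\notin I}d\chi(t_j)$. For $I\subset J$, the forms in $\mathcal B_J\wedge\chi_I$ decay as required.

Those with $J\neq\emptyset$ span a subcomplex $\mathcal B$, because differentiating along $N$ can only enlarge $J$ and differentiating along $A$ shrinks $I$. For fixed $J\ne\emptyset$ the differential along $A$ is acyclic, since each $i\in J$ contributes a tensor factor $\chi(t_i)\mapsto d\chi(t_i)$. Hence $\mathcal B$ is acyclic.

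Take $\psi\in C_c^\infty(N)$ with $\psi(e)=1$. Then $d(\psi\chi_\emptyset)\in\mathcal B$, so it equals $d\sigma$ for some $\sigma\in\mathcal B$. As $\sigma$ vanishes on $Ao$, we can take $\omega_0=\psi\chi_\emptyset-\sigma$.
\end{proof}

\section{Proving Theorem \ref{vanish}}\label{provevanish}

In this section $G$ is standard and $r\ge1$. We identify $A$ with $\la$. The action of $\la$ on $\g$ is diagonalizable.

\subsection{Forms along a flat.}

For a compact convex polytope $\Delta\subset\la^*$, let $\Sc_\Delta$ be the space of functions $\varphi$ on $A$ such that $e^\lambda\varphi$ is a Schwartz function for every $\lambda\in\Delta$.

\begin{lemma}\label{poincare}
A closed $k$-form on $A$ with coefficients in $\Sc_\Delta$ has a primitive with coefficients in $\Sc_\Delta$ if $k<r$. The same holds if $k=r$, $0\in\Delta$ and the form has integral zero.
\end{lemma}
\begin{proof}
If $0\notin\Delta$, choose $H\in\la$ positive on $\Delta$. Then $\varphi\mapsto-\int_0^\infty\varphi(\cdot+tH)\,dt$ inverts $\partial_H$ on $\Sc_\Delta$, and the complex is acyclic by Cartan's formula.

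Suppose $0\in\Delta$. A closed $0$-form is a decaying constant, so it is zero. For $k\geq1$, note that $\max_{\lambda\in\Delta}\lambda$ is nonnegative and homogeneous. So integrating radially from infinity gives a primitive on $A\setminus\{0\}$ with the required decay. Cut it off near $0$ and subtract its differential. What remains is a closed form with compact support, and we apply the compactly supported Poincar\'e lemma.
\end{proof}

For $Y\in\g$ let $Y$ also denote the left invariant vector field, and let $\bar Y$ denote the right invariant one. These extend to commuting differential operators $D$ and $\bar D$, for $D\in U(\g)$. If $Y$ has weight $\beta$, then $Y=e^{\beta(a)}\bar Y$ at $a\in A$.

A \emph{jet} is a smooth function on $G$ modulo functions that vanish to infinite order on $A$. Let $\J$ be the space of jets $\phi$ such that $\bar DD'\phi|_A$ is Schwartz for all $D,D'$. Let $\mathcal A^k=\mathrm{Hom}(\Lambda^k\g,\J)$ be the space of $k$-forms with coefficients in $\J$ in a left invariant frame. Right invariant fields act on $\mathcal A^k$ by Lie derivative, that is, on the coefficients.

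\begin{prop}\label{jets}
A closed form $\sigma\in\mathcal A^k$ is exact in $\mathcal A^*$ if $k<r$. It is also exact if $k=r$ and $\int_A\bar D\sigma=0$ for all $D\in U(\g)$.
\end{prop}
\begin{proof}
Let $\J_n$ consist of the elements of $\J$ whose derivatives of order less than $n$ vanish on $A$. Any series $\sum\phi_n$ with $\phi_n\in\J_n$ defines an element of $\J$.

Choose a weight basis $Y_i$, with weights $\beta_i$, of an invariant complement to $\la$ in $\g$. For $\phi\in\J_n$ and a multi-index $I$ with $|I|=n$, put $\phi_I=\bar Y^I\phi|_A$. Replacing some factors $\bar Y_i$ by $Y_i$ multiplies $\phi_I$ by the corresponding $e^{\beta_i}$. Thus $\phi_I\in\Sc_{\Delta_I}$, where $\Delta_I=\sum I_i[0,\beta_i]$. We get an injection
\begin{equation}\label{symbol}
\J_n/\J_{n+1}\longrightarrow\bigoplus_{|I|=n}\Sc_{\Delta_I},
\end{equation}
which commutes with the left invariant fields of $\la$.

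\head{Claim:} The map (\ref{symbol}) is onto.

\medskip\noindent Let $\varphi\in\Sc_{\Delta_I}$. Using a partition of unity with bounded derivatives, we may assume that $\varphi$ is supported within distance $1$ of one chamber of the arrangement of the nonzero $\beta_i$. Write $\g=\g^-\oplus\g^+$, where $\g^-$ is the sum of the weight spaces that are negative on this chamber and $\g^+$ is the sum of the others. Both are subalgebras. Near $A$ we use the coordinates
$$\exp(y^-)\,a\,\exp(y^+),$$
where $y^\pm$ is a linear combination of the $Y_i\in\g^\pm$.

To express a right invariant field in these coordinates, one moves an element of $\g^+$ past $a$ from left to right. For a left invariant field, one moves an element of $\g^-$ past $a$ from right to left. The operators $\Ad(a^{-1})|_{\g^+}$ and $\Ad(a)|_{\g^-}$ are bounded, with all their derivatives, on the support of $\varphi$. So the coefficients of all invariant fields have bounded derivatives there. It follows that the jet
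$$\phi=\exp\Big(\sum_{Y_i\in\g^+}I_i\beta_i(a)\Big)\varphi(a)\,y^I/I!$$
lies in $\J_n$. It has $\phi_I=\varphi$, and its other components vanish. This proves the claim.

\medskip Twisting $\Sc_\Delta$ by a character of $\la$ amounts to translating $\Delta$. So Lemma \ref{poincare}, applied successively for $n=0,1,2,\dots$, gives
$$H^k(\la,\J\otimes\Lambda^j(\g/\la)^*)=0\quad\text{for all $k<r$ and all $j$.}$$
These groups form the first page of the Hochschild-Serre spectral sequence of the subalgebra $\la$ \cite{HS}. Hence $H^k(\g,\J)=0$ for $k<r$, and $H^r(\g,\J)$ injects into $H^r(\la,\J)$.

It remains to show that $\phi\in\J$ is trivial in $H^r(\la,\J)$ if $\int_A\bar D\phi=0$ for all $D$. Subtracting a coboundary preserves this condition. If $\phi\in\J_n$, then every $\phi_I$ has integral zero, and $0\in\Delta_I$. So Lemma \ref{poincare} lets us subtract the coboundary of a cochain with values in $\J_n$ and land in $\J_{n+1}$. Summing these cochains finishes the proof.
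\end{proof}

\subsection{Flats detect the pairing.}

On $\mathcal A^*\otimes\Lambda^*\g$ we have the exterior derivative $d$ and the Chevalley-Eilenberg boundary
\begin{align*}
\partial(\sigma\otimes Y_0\wedge\dots\wedge Y_k)={}&\sum_i(-1)^i\,\bar Y_i\sigma\otimes Y_0\wedge\cdots\widehat{Y_i}\cdots\wedge Y_k\\
&+\sum_{i<j}(-1)^{i+j}\sigma\otimes[Y_i,Y_j]\wedge Y_0\wedge\cdots\widehat{Y_i}\cdots\widehat{Y_j}\cdots\wedge Y_k .
\end{align*}
They commute. On $\mathcal A^k\otimes\Lambda^k\g$ define $\tr(\sigma\otimes Y)=\sigma_e(Y)$. Cartan's formula for $d\sigma(\bar Y_0,\dots,\bar Y_k)$ says that $\tr\circ\, d=\tr\circ\,\partial$.

\begin{prop}\label{descent}
Let $W\in\mathcal A^k\otimes\Lambda^k\g$ satisfy $dW=\partial W=0$. If $k<r$, or if $k=r$ and $\int_A\bar DW=0$ for all $D$, then $\tr W=0$.
\end{prop}
\begin{proof}
If $k=0$, then $W=0$. Otherwise $W=dW_1$ by Proposition \ref{jets}, so $\tr W=\tr\partial W_1$. The element $\partial W_1$ satisfies the hypotheses with $k-1$ in place of $k$, and we conclude by induction.
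\end{proof}

Let $\omega$ and $\zeta=\sum u'_i\otimes Y_i$ be as in Theorem \ref{vanish}. For $u'\in E'^\infty$, the matrix coefficients $x\mapsto\langle x\,\omega(\cdot),u'\rangle$ define a closed form $\omega_{u'}$ on $G$. Its jet lies in $\mathcal A^k$ by Lemma \ref{decay}. The element
\begin{equation}\label{W}
W=\sum\omega_{u_i'}\otimes Y_i
\end{equation}
satisfies $dW=\partial W=0$ and $\tr W=\langle\omega,\zeta\rangle$. This proves Theorem \ref{vanish} for $k<r$.

Now let $k=r$. Fix a basis $H_1,\dots,H_r$ of $\la$, put $w=\omega(H_1,\dots,H_r)$, and define the \emph{flat integral}
$$\mathcal I(u')=\int_A\langle aw,u'\rangle\,da .$$
This is a continuous functional on $E'^\infty$. For $\eta\in C_c^\infty(G)$, the integral $\eta\mathcal I=\int_A\eta aw\,da$ converges in $E$. The components of $\int_A\bar DW$ are the values of $\mathcal I$ on derivatives of the $u'_i$.

\subsection{Invariance under the radical.}

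\begin{prop}\label{invariant}
The functional $\mathcal I$ is $R$-invariant. In particular, $R$ fixes $\eta\mathcal I\in E$ for every $\eta$.
\end{prop}
\begin{proof}
Let $v\in\g$ have weight $\beta$. The cocycle identity on $(v,H_1,\dots,H_r)$ gives $vw=\sum(H_i-\beta(H_i))w_i$ for some $w_i\in E^\infty$. If $D\in U(\g)$ has weight $-\beta$, then $Dvw=\sum H_iDw_i$, and $Dv$ commutes with $A$. Hence
\begin{equation}\label{kill}
\mathcal I\text{ is annihilated by every product of weight vectors of total weight }0.
\end{equation}

We move up the derived series of $\lr$. Let $\mathfrak v$ be one of its terms, and assume that $\mathcal I$ is invariant under the normal subgroup $U$ with Lie algebra $[\mathfrak v,\mathfrak v]$. Let $\Pi$ be the mean ergodic projection onto $U$-invariant vectors. It commutes with $G$ and is a contraction on $L^q$ for $1<q<\infty$. Each $\eta\mathcal I$ is $U$-invariant, so $\mathcal I=\mathcal I\circ\Pi$.

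It is enough to show that $\mathcal I$ is invariant under $\exp V$ for each irreducible $L$-submodule $V\subset\mathfrak v$. If $V$ is trivial, this is (\ref{kill}). So assume that $V$ is nontrivial. On $U$-invariant vectors, $V$ acts as a vector group. Let $M_{v,T}$ be the average of $\exp(tv)$ over $0\le t\le T$.

\head{Claim:} Let $v,x\in V$ with $v\neq0$, and let $\eta\in C_c^\infty(L)$. Then $M_{v,T}(1-\exp x)\,\eta\,\Pi$ has norm $O(T^{-c})$ on $E'$.

\medskip\noindent By interpolation it suffices to prove this on $L^2$. Let $B$ be the support of $\eta$. By Cauchy-Schwarz and the spectral theorem for $V$, the square of the norm is at most
$$C\sup_{\xi\in V^*}\ \min(1,\|\xi\|^2)\int_B\min\big(1,\,|T\xi(l^{-1}v)|^{-2}\big)\,dl .$$
For $\|\xi\|\le T^{-1/2}$ the expression is $O(T^{-1})$. For the other $\xi$ we use irreducibility. It shows that $\xi\mapsto(l\mapsto\xi(l^{-1}v))$ embeds $V^*$ in the analytic functions on $L$. The standard sublevel estimate for a finite dimensional space of analytic functions then shows that $|\xi(l^{-1}v)|\ge T^{-1/4}\|\xi\|$ outside a subset of $B$ of measure $O(T^{-c})$. Outside that subset the integrand is at most $T^{-1/2}$. This proves the claim.

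\medskip Let $v_1,\dots,v_n$ be a weight basis of $V$. Its weights sum to zero. Put $u=(1-\exp x)\eta u'$, where $u'$ is smooth and $U$-invariant. The vector $\prod_j(1-M_{v_j,T})u$ is $v_1\cdots v_n$ applied to a smooth vector, so $\mathcal I$ vanishes on it by (\ref{kill}). Expanding the product,
$$\mathcal I(u)=\sum_{J\ne\emptyset}\pm\,\mathcal I(u_J),\qquad u_J=\prod_{j\in J}M_{v_j,T}\,u .$$
By the claim, $\|u_J\|=O(T^{-c})$. Each Sobolev norm of $u_J$ is at most polynomial in $T$, because $V\subset[\lv,\lr]$ consists of ad-nilpotent elements. Therefore
$$|\mathcal I(u_J)|\le C\int_A\min\big(T^{-c},\,T^Ce^{-\delta|a|}\big)\,da\le CT^{-c}\log^rT .$$
Letting $T\to\infty$ gives $\mathcal I(u)=0$. Now let $\eta$ run through an approximate identity.
\end{proof}

\noindent If $R$ fixes no nonzero vector of $E$, then $\mathcal I=0$. Proposition \ref{descent} now completes the proof of Theorem \ref{vanish}.

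\section{Application: The Levi factor.}\label{applevi}

In this section we prove the following.

\begin{thm}\label{random}
Let $G_1,G_2$ be quasi-isometric standard groups with $L_1,L_2\ne1$. There are a quasi-isometry $g:X_1\to X_2$ and a random quasi-isometry $f:G_1\to G_2$, with nonrandom constants, such that
$$\E\exp\big(\delta\, d(\pi f(x),g(\pi x))\big)\le C\qquad\text{for every }x\in G_1 .$$
\end{thm}

\noindent Being both amenable and unimodular is a quasi-isometry invariant \cite[Section 4.F]{CH}. So $L_1=1$ if and only if $L_2=1$. Theorem \ref{levi} therefore follows from Theorem \ref{random}, Lemma \ref{model} and the classification of symmetric spaces.

\subsection{The space of quasi-isometries.}

The groups $S_i$ are uniformly contractible and have bounded geometry. So we can choose coarsely inverse quasi-isometries $f_0:G_1\to G_2$ and $f_0':G_2\to G_1$ that are smooth, with bounded derivatives of every order. The group $G_1\times G_2$ acts on such pairs by
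$$(x_1,x_2)(f,f')=(x_2fx_1^{-1},\,x_1f'x_2^{-1}).$$
Let $\Sigma$ be the closure of the orbit of $(f_0,f_0')$ in the $C^\infty$ topology on compact sets. We write its points as $y=(f,f')$. The proper equivariant maps $y\mapsto f'(e)$ and $y\mapsto f(e)$ give decompositions $\Sigma=G_i\times Y_i$, with $Y_i=\Sigma/G_i$ compact.

Since $R_2$ is amenable, it preserves a probability measure $\nu$ on $Y_1$. All constants below are independent of $\nu$. The product $\tilde m$ of Haar measure and $\nu$ is a measure on $\Sigma$. It is invariant under $G_1\times R_2$, because $G_1$ is unimodular. Since $R_2$ is unimodular, $\tilde m$ descends to a $G_1$-invariant measure $m$ on
$$\Omega=\Sigma/R_2 .$$
Explicitly, let $\theta\ge0$ be any function on $G_2$ with $\int_{R_2}\theta(sx)\,ds=1$ for all $x$. Then
\begin{equation}\label{weil}
\int_\Omega F\,dm=\int_{Y_1}\int_{G_1}F(x^{-1}y)\,\theta(f(x))\,dx\,d\nu(y).
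\end{equation}
Define $b:\Omega\to X_2$ by $b(y)=\pi f(e)$.

\begin{lemma}\label{omega}
\begin{enumerate}
\item $m\{d(b,o)\le t\}\le Ce^{Ct}$.
\item For $F\ge0$ on $\Omega$,
$$\int_{Y_1}\int_{L_2}F(f'(l)^{-1}y)\,dl\,d\nu(y)\le C\int_\Omega\sup_{|x|\le1}xF\,dm .$$
\item The action of $G_1$ on $(\Omega,m)$ is tempered.
\end{enumerate}
\end{lemma}
\begin{proof}
For $l\in L_2$ and $s\in R_2$ put $\theta(ls)=\theta_0(s)$, where $\theta_0$ is a continuous compactly supported probability density that is positive on a large ball. Then $\theta\circ f$ is supported in a bounded neighborhood of $f'(L_2)$, and is bounded below on the unit neighborhood. So (1) and (2) follow from (\ref{weil}), since quasi-isometries coarsely preserve volume.

For (3), put $\theta_n(sl)=\eta_n(s)$, where the $\eta_n$ are probability densities on $R_2$ that are asymptotically right invariant. Multiplication by $\theta_n(f(e))^{1/2}$ is an isometric embedding of $L^2(\Omega)$ in $L^2(\Sigma,\tilde m)$. For any $x,x'\in G_2$ we have $\int_{R_2}|\theta_n(sx)-\theta_n(sx')|\,ds\to0$. So these embeddings asymptotically commute with $G_1$. Finally, $L^2(\Sigma,\tilde m)$ is a multiple of the regular representation of $G_1$.
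\end{proof}

\subsection{A cocycle and a cycle.}

\begin{prop}\label{conc}
For every $\nu$ and every $q\in X_2$ there is an $R_1$-invariant function $\psi\ge0$ on $\Omega$ with $\int\psi\,dm=1$ and $\int e^{\delta d(b,q)}\psi\,dm\le C$.
\end{prop}
\begin{proof}
Translating $\nu$ by an element of $L_2$, we may assume that $q=o$. Let $\omega_0$ be the form on $X_2$ given by Lemma \ref{form}. Define $\omega(y)$ to be the value at $e$ of $(\pi f)^*\omega_0$. This function and all its derivatives are $O(e^{-\delta d(b,o)})$. Fix $p$ large. By Lemma \ref{omega}(1), $\omega$ is a smooth cocycle of degree $r_2$ with values in $E=L^p(\Omega)$, and its Sobolev norms are bounded independently of $\nu$.

\head{The cycle.} A smooth cochain $\sigma$ gives, for almost every $y$, a smooth form $\sigma_y$ on $G_1$ whose value at $x$ is $\sigma(x^{-1}y)$. We have $(d\sigma)_y=d\sigma_y$ and $\omega_y=(\pi f)^*\omega_0$. Choose a probability density $\eta_2\in C_c^\infty(L_2)$, supported so close to $e$ that
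$$\gamma=\int\eta_2(l)\int_{lA_2o}\omega_0\,dl\ne0 .$$
For $\sigma$ of degree $r_2$ put
$$\Lambda(\sigma)=\int_{Y_1}\int_{L_2}\eta_2(l)\int_{lA_2}(f')^*\sigma_y\;dl\,d\nu(y).$$

To check convergence, let $\sigma$ have any degree and put $F(l)=\int\sup_{k\in K_2}|(f')^*\sigma_y|(lk)\,d\nu(y)$. By Lemma \ref{omega}(2), the norm of $F$ in $L^p(L_2)$ is bounded by a Sobolev norm of $\sigma$. Lemma \ref{decay}, applied to right translation on $L_2$, shows that $\int\eta_2(l)F(la)\,dl$ decays exponentially in $a\in A_2$. So $\Lambda$ is bounded by a Sobolev norm, and by Stokes' theorem it vanishes on coboundaries.

The map $\pi ff'$ is Lipschitz and at bounded distance from $\pi$. Since $\omega_0$ decays exponentially, the geodesic homotopy between these maps does not change its integral over a flat. Hence $\Lambda(\omega)=\gamma$.

Let $Q$ be the average of the natural action of $G_1$ on cochains against a fixed smooth compactly supported probability density. It is a smoothing chain map and acts trivially on cohomology. So $\zeta_0=\Lambda Q$ has coefficients of bounded norm in $E'$. Moreover $\zeta=\zeta_0Q$ is a smooth cycle with bounded Sobolev norms, and $\langle\omega,\zeta\rangle=\gamma$. Theorem \ref{vanish} gives $r_2\ge r_1$. By symmetry $r_1=r_2$.

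\head{A uniform lower bound.} As $\nu$ varies, the forms $W$ of (\ref{W}) have trace $\gamma$. Their derivatives are uniformly bounded on compact sets and have uniform exponential decay along $A_1$. By Arzel\`a-Ascoli and Proposition \ref{descent}, no sequence of them can have $\int_{A_1}\bar DW\to0$ for every $D$. So there are $\e>0$ and a finite set of operators $D$ such that, for every $\nu$, one of these integrals has norm at least $\e$.

The components of $\int_{A_1}\bar DW$ are sums of pairings of vectors $\eta\mathcal I$ with coefficients of $\zeta_0$. The functions $\eta\in C_c^\infty(G_1)$ that occur depend only on $D$ and $Q$. Thus $\|\eta\mathcal I\|\ge c$ for some $\eta$ in a fixed finite set.

\head{Localization.} Recall that $\eta\mathcal I=\int\eta aw\,da$. Split $w$ according to whether $d(b,o)\le t/2$. The outer part is dominated by a $K_1$-invariant function of norm $O(e^{-ct})$. The inner part contributes on the set $\{d(b,o)>t\}$ only when $|a|\ge ct-C$. By Lemma \ref{decay}, the restriction of $\eta\mathcal I$ to that set has norm $O(e^{-ct})$.

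By Proposition \ref{invariant}, $\eta\mathcal I$ is $R_1$-invariant. So we can take $\psi=|\eta\mathcal I|^p/\|\eta\mathcal I\|^p$.
\end{proof}

\subsection{Constructing the map of symmetric spaces.}

We now prove Theorem \ref{random}. Say that a random point $z$ is \emph{concentrated at} $q$ if $\E e^{\delta d(z,q)}\le C$, with the constants of Proposition \ref{conc}.

Let $\sigma_2$ be an ergodic component, for $R_1$, of one of the probability measures $\psi m$. It lifts to a measure $\sigma$ on $\Sigma$ that is invariant and ergodic under $R_1\times R_2$. This in turn descends to a measure on $\Sigma/R_1$, which is ergodic under $R_2$ and has total mass $\kappa\in(0,\infty]$. Call it $\sigma_1$.

The image of $\sigma_2$ in $Y_2$ is an $R_1$-invariant probability measure. Use it to repeat the construction with $G_1$ and $G_2$ exchanged. The resulting measure on $\Sigma/R_1$ is $\int_{L_2}l\sigma_1\,dl$. By ergodicity, the function given by Proposition \ref{conc} is constant on almost every $l\sigma_1$. So $\kappa<\infty$, and $\psi$ times this measure is a mixture of the probability measures $l\sigma_1/\kappa$.

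Write $\mathbb P_1=\sigma_1/\kappa$ and $\mathbb P_2=\sigma_2$. One member of the mixture must be concentrated, which gives (A) below. Starting from $\mathbb P_1$ in the same way gives (B).
\begin{enumerate}
\item[(A)] For each $q_1\in X_1$ there is $l_2\in L_2$ such that $\pi f'(l_2)$ is concentrated at $q_1$ under $\mathbb P_1$. Put $g(q_1)=l_2o$.
\item[(B)] For each $q_2\in X_2$ there is $l_1\in L_1$ such that $\pi f(l_1)$ is concentrated at $q_2$ under $\mathbb P_2$. Put $g'(q_2)=l_1o$.
\end{enumerate}

Choose $\rho$ so that a concentrated point is within $\rho$ of its center with probability at least $1/2$. For $l_i\in L_i$, compute $\sigma\{d(f(l_1),l_2)\le\rho+C\}$ in two ways, by integrating first over $R_2$ or first over $R_1$. This gives
\begin{equation}\label{transport}
\mathbb P_2\big(d(\pi f(l_1),l_2o)\le\rho\big)\le C\kappa\,\mathbb P_1\big(d(\pi f'(l_2),l_1o)\le C\big).
\end{equation}
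The symmetric inequality holds with $\kappa^{-1}$ in place of $\kappa$. With (A) and (B), these show that $c\le\kappa\le C$.

Given $q_1$, take $l_2$ as in (A), and then take $l_1$ as in (B) for $q_2=l_2o$. By (\ref{transport}), the point $\pi f'(l_2)$ lies within $C$ of $l_1o$ with probability at least $c$. It is also concentrated at $q_1$. Hence $d(g'g(q_1),q_1)\le C$. In the same way $gg'$ is at bounded distance from the identity.

Since $f$ is Lipschitz, it follows that $\E\exp(\delta d(\pi f(l),g(lo)))\le C$ under $\mathbb P_2$, for every $l\in L_1$. This estimate shows that $g$ is coarsely Lipschitz, and by symmetry so is $g'$. Thus $g$ is a quasi-isometry.

By $R_1$-invariance, $\pi f(sl)$ and $\pi f(l)$ have the same law for $s\in R_1$. To get a random map, choose in each $R_2$-orbit the point with $f(e)\in L_2$. This proves Theorems \ref{random} and \ref{levi}.

\section{Application: Quasi-isometric classification.}\label{appperfect}

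We now prove Theorem \ref{perfect}. Standard groups with the same Lie algebra have a common finite cover, so they are quasi-isometric.

Conversely, let $G_1$ be perfect and quasi-isometric to $G_2$. We may assume that $L_1\ne1$, since otherwise $G_1$ is trivial. By Theorem \ref{levi}, $r_1=r_2$. The exponential radical has codimension $r_1$ in $S_1$, and codimension at least $r_2+\dim\g_2/[\g_2,\g_2]$ in $S_2$. So $G_2$ is perfect as well.

Both radicals are therefore nilpotent and satisfy (\ref{dist}). We identify them with their Lie algebras, and write $l\cdot u=lul^{-1}$ for the linear action of $L_i$.

\subsection{Setting up the induction.}

Call a pair $(f,g)$ \emph{admissible} if it satisfies Theorem \ref{random} with fixed constants, $g(o)=o$, and $f(e)\in L_2$. For $l\in L_1$ choose $\hat l\in L_2$ with $\hat lo=g(lo)$, taking $\hat e=e$. For $u\in R_1$ let $\psi(u,l)\in R_2$ be defined by $f(ul)\in\psi(u,l)L_2$.

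\head{Small families.} We consider families of random vectors indexed by an admissible pair and by finitely many elements of $G_1$. Such a family is \emph{small} if there are $\e\in(0,1)$ and $C$ such that $\E\|z\|^\e\le C(1+t)^C$, where $t$ is the largest length of the indexing elements. A polynomial in small families is small. So is a sum of at most $C(1+t)^C$ members of a small family. By (\ref{dist}), the bound is polylogarithmic in $\|u\|$ for $u\in R_1$.

Suppose that $d(ul,u'l')\le1$. Then $f(ul)^{-1}f(u'l')$ is bounded. By Theorem \ref{random}, the distance from $\hat l$ to the $L_2$-component of $f(ul)$ has a bounded exponential moment. Hence
\begin{equation}\label{step}
\hat l^{-1}\cdot\big(\psi(u,l)^{-1}\psi(u',l')\big)\quad\text{has a bounded $\e$-th moment.}
\end{equation}

\begin{prop}\label{poly}
For each admissible pair there is a random polynomial map $F:R_1\to R_2$ of bounded degree such that $F(u)^{-1}\psi(u,e)$ is small.
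\end{prop}

\noindent Two remarks apply whenever this statement is known, whether in $R_2$ or in a quotient of it.

First, $\psi(u,e)$ has a bounded $\e$-th moment for $\|u\|\le1$. By interpolation, so do the coefficients of $F$.

Second, the pair $\big(\hat l^{-1}\psi(e,l)^{-1}f(l\,\cdot),\ \hat l^{-1}g(l\,\cdot)\big)$ is again admissible. Let $F^l$ be its polynomial, and put
$$F_l(u)=\psi(e,l)\,\big(\hat l\cdot F^l(l^{-1}\cdot u)\big).$$
Then $\hat l^{-1}\cdot(F_l(u)^{-1}\psi(u,l))$ is small.

We prove Proposition \ref{poly} by induction on the lower central series of $R_2$. Work in a quotient of $R_2$ by a term of this series, and let $Z$ be the last nontrivial term in the quotient. Assume the proposition modulo $Z$. Choose an $L_2$-invariant complement to $Z$, and lift the polynomials $F_l$ to it. Then
$$\psi(u,l)=F_l(u)\,\phi(u,l)\,\varepsilon(u,l),\qquad\phi(u,l)\in Z,\qquad \hat l^{-1}\cdot\varepsilon(u,l)\text{ small}.$$
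We must show that $\phi(u)=\phi(u,e)$ is the sum of a polynomial and a small family. Since $Z$ is central, (\ref{step}) gives
\begin{equation}\label{increment}
\phi(u',l')-\phi(u,l)=-\mathrm{pr}_Z\big(F_l(u)^{-1}F_{l'}(u')\big)+\hat l\cdot(\text{small})
\end{equation}
whenever $d(ul,u'l')\le1$. Here $\mathrm{pr}_Z$ is the linear projection onto $Z$. We treat each irreducible $L_2$-summand $W$ of $Z$ separately, and from now on $\phi$ denotes the component in $W$.

\subsection{Differences along rays.}

Write $\Delta_h\phi(u)=\phi(uh)-\phi(u)$. Call a family of functions on $R_1$ \emph{tame} if there is $n$ such that $\Delta_{h_1}\cdots\Delta_{h_n}\phi(u)$ is small for all $u,h_1,\dots,h_n\in R_1$. Small families and random polynomials of bounded degree are tame. Sums and right translates of tame families are tame. If the family of all $\Delta_h\phi$ is tame, then so is $\phi$.

\begin{lemma}\label{tame}
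The function $\phi$ is tame.
\end{lemma}
\begin{proof}
Take a path from $e$ to $h$ in $G_1$ with $O(1+|h|)$ unit steps $h_jl_j$. Translate it by $u$ and sum (\ref{increment}) along it. We get
\begin{equation}\label{path}
\Delta_h\phi(u)=(\text{a polynomial in $u$ of bounded degree})+\sum_j\hat l_j\cdot z_j,
\end{equation}
with $z_j$ small. If $W$ is trivial, this finishes the proof. So assume that $W$ is nontrivial.

For an irreducible module $V$ and $\xi=kP$, let $V_\xi$ be the translate by $k$ of the highest restricted weight space. Let $V\subset\lr_1$ be an irreducible $L_1$-submodule. We claim that:
\begin{enumerate}
\item[(a)] if $V$ is nontrivial, $h\in V_\xi$, and $\lambda\in(W^*)_{\partial g(\xi)}$ is a unit vector, then $\lambda\Delta_h\phi$ is tame;
\item[(b)] if $V$ is trivial and $h\in V$, then $\Delta_h\phi$ is tame.
\end{enumerate}
Put $l_t=k\exp(tH)$. By (\ref{ray}), $|\lambda(\hat l_t\cdot z)|\le Ce^{-ct}\|z\|$ for $\lambda$ as in (a). Let $t=C(1+|h|)$ with $C$ large. We use a path that follows the ray from $e$ to $l_t$, crosses to $hl_t$, and returns to $h$ along the translate of the ray by $h$.

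In case (a) the crossing is a single step, because $\|l_t^{-1}\cdot h\|\le1$. In case (b) we have $hl_t=l_th$, so the crossing takes $O(1+|h|)$ steps. On these steps the estimate for $\lambda$ loses a factor $e^{O(1+|h|)}$, which $e^{-ct}$ absorbs. In both cases $\lambda$ of the last sum in (\ref{path}) is small. This proves (a). It also proves (b), since the spaces $(W^*)_{\xi'}$ span $W^*$.

Choose a central series $\lr_1=\mathfrak n_0\supset\mathfrak n_1\supset\dots\supset0$ of $L_1$-invariant ideals with irreducible quotients. We show by induction on $i$ that a family $\phi$ satisfying (a) and (b) is tame, provided that $\Delta_h\phi$ is tame for $h\in\mathfrak n_i$. The case $i=0$ holds by definition, and the last case is the lemma.

Suppose that $\Delta_h\phi$ is tame for $h\in\mathfrak n_{i+1}$, and write $\mathfrak n_i=V\oplus\mathfrak n_{i+1}$. Modulo tame families, $\mathfrak n_{i+1}$ acts trivially on the translates of $\phi$. So $V$ acts on them as a central vector group. If $V$ is trivial, then (b) and the induction hypothesis apply at once.

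Otherwise put $n=\dim W$. Choose points $\xi_{j,s}\in L_1/P_1$, for $1\le j\le n$ and $1\le s\le\dim V$, such that
$$\sum_sV_{\xi_{j,s}}=V\ \text{ for each }j,\qquad \sum_j(W^*)_{\partial g(\xi_{j,s_j})}=W^*\ \text{ for each }(s_1,\dots,s_n).$$
Each condition is open and dense, by irreducibility and because $\partial g$ is a homeomorphism. The maps $\partial g$ lie in a compact set, so the choice can be made with uniform bounds on the resulting decompositions.

Given $v_1,\dots,v_n\in V$, write $v_j=\sum_sv_{j,s}$ with $v_{j,s}\in V_{\xi_{j,s}}$. Modulo tame families, $\Delta_{v_1}\cdots\Delta_{v_n}\phi$ is a sum of translates of the functions $\prod_j\Delta_{v_{j,s_j}}\phi$. The factors commute, so by (a) such a function becomes tame after we apply any $\lambda\in(W^*)_{\partial g(\xi_{j,s_j})}$, for any $j$. These $\lambda$ span $W^*$. Hence $\Delta_{v_1}\cdots\Delta_{v_n}\phi$ is tame.

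By centrality, $\Delta_{v_2}\cdots\Delta_{v_n}\phi$ still satisfies (a) and (b). We have just shown that its differences along $\mathfrak n_i$ are tame, so it is tame by the induction hypothesis. Removing the differences one at a time in this way shows that $\phi$ is tame.
\end{proof}

\subsection{Approximation by a polynomial.}

We finish the proof of Proposition \ref{poly} with a version of Whitney's approximation argument. By (\ref{increment}) and the bound on the coefficients of $F$,
\begin{equation}\label{cont}
\Delta_h\phi(u)\text{ is small when }\|h\|\le(2+\|u\|)^{-C}.
\end{equation}
Use Malcev coordinates $u=\exp(t_1Y_1)\cdots\exp(t_dY_d)$, and work in the cube $[-T,T]^d$. Changing one coordinate is right multiplication along a one-parameter subgroup whose generator has polynomial size. By Lemma \ref{tame}, there is $n\ge2$ such that the $n$-th differences of $\phi$ in each coordinate are small. Here this means that their $\e$-th moments are polylogarithmic in $T$.

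For a segment $J$ parallel to an axis, let $p_J$ interpolate $\phi$ at $n$ equally spaced points of $J$, including the endpoints. Let $J'$ be a half of $J$. The nodes of $J$ and of $J'$ lie in one arithmetic progression of $2n-1$ points. On this progression $\phi$ differs by a small amount from a single polynomial of degree less than $n$. So $p_J-p_{J'}$ is small on $J$.

Starting from a full segment across the cube, halve $O(\log T)$ times toward a given point and then use (\ref{cont}). This shows that $\phi-p_J$ is small on $J$. Interpolating in each coordinate in turn gives a polynomial $p_T$ of bounded degree such that $\phi-p_T$ is small on the cube.

The difference $p_{2T}-p_T$ is small on the cube. So each of its coefficients of degree $j$ is $T^{-j}$ times a small quantity. It follows that the nonconstant coefficients of $p_{2^i}$ converge as $i\to\infty$. Let $p$ have these limits as its nonconstant coefficients, and have the same constant term as $p_1$. Summing over dyadic scales shows that $\phi-p$ is small.

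Multiplying $F$ by the polynomials $p$ obtained for the summands $W$ completes the induction.

\subsection{Showing that the Lie algebras are isomorphic.}

By interpolation on large grids, a random polynomial of bounded degree that is small must be almost surely constant.

\head{The polynomial is affine.} For fixed $h$, the polynomial $F(u)^{-1}F(uh)$ is small by (\ref{step}), so it does not depend on $u$. Apply this to a countable dense set of $h$. We get $F(u)=F(e)\Phi(u)$ for a random homomorphism $\Phi:R_1\to R_2$.

\head{It is an isomorphism.} By Fubini's theorem and Markov's inequality, the following holds with probability tending to $1$ as $T\to\infty$. For all but one percent of the $u$ with $\|u\|\le T$,
$$d(f(u),F(u))\le C\sqrt{\log T}.$$
If $\ker\Phi\neq0$, then it contains a central unit vector $Y$. For a small fixed $c$, the estimate then holds at two points $u$ and $u+cTY$. These points have the same image under $F$, but by (\ref{dist}) they are at distance comparable to $\log T$. This is impossible, since $f$ is a quasi-isometry. So $\Phi$ is almost surely injective. By symmetry $\dim R_1=\dim R_2$, and $\Phi$ is an isomorphism.

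\head{It matches the Levi subgroups.} For fixed $l$, (\ref{step}) shows that $F(u)^{-1}F_l(u)$ is small in $u$, and hence constant. So $F$ and $F_l$ induce the same linear map $\bar\Phi$ between the abelianizations. The bound on the coefficients of $F^l$ now gives
$$\E\|\hat l^{-1}\bar\Phi\,l\|^\e\le C\quad\text{for all }l\in L_1 .$$

Let $\mathcal V$ be the linear span of the support of the law of $\bar\Phi$. By compactness, every linear map $\Theta$ on $\mathcal V$ satisfies $\E\|\Theta\bar\Phi\|^\e\ge c\|\Theta\|^\e$. So the maps $\Psi\mapsto\hat l^{-1}\Psi l$ are uniformly bounded on $\mathcal V$. We can therefore fix one isomorphism $\Phi$ with
$$\sup_l\|\hat l^{-1}\bar\Phi\,l\|<\infty .$$

Use $\Phi$ to identify both radicals with one Lie algebra $\lr$. Let $\bar L_i$ be the image of $L_i$ in $SL(\lr/[\lr,\lr])$. Then $\bar L_1\subset\bar L_2B$ for some compact set $B$. Since $g$ is coarsely onto, we can arrange that $\bar L_2\subset\bar L_1B$ as well.

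By Chevalley's theorem, $\bar L_2$ is the identity component of the stabilizer of a vector $v$ in some rational representation. The orbit $\bar L_1v\subset B^{-1}v$ is bounded. Since $L_1$ has no compact factors, $\bar L_1$ fixes $v$. So $\bar L_1\subset\bar L_2$, and by symmetry the two groups are equal.

The automorphisms of $\lr$ that act trivially on $\lr/[\lr,\lr]$ form a unipotent group. So the images of $L_1$ and $L_2$ in $\mathrm{Aut}(\lr)$ are Levi subgroups of the same group, and they are conjugate by Malcev's theorem.

Thus $\g_1$ and $\g_2$ become isomorphic after we remove the simple direct factors that act trivially on the radical. These factors agree too, because $\lv(G_1)\simeq\lv(G_2)$. This proves Theorem \ref{perfect}.

\begin{proof}[Proof of Corollary \ref{kazhdan}]
By Lemma \ref{model} we may pass to standard models. A standard group with property (T) has no nonzero homomorphism to $\R$, so it is perfect. By Theorem \ref{perfect}, any standard group quasi-isometric to it has the same Lie algebra. The two groups then have a common finite cover, so both have property (T). A lattice has property (T) if and only if the ambient group does \cite{BHV}.
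\end{proof}

\begin{thebibliography}{MSW}
\bibitem[BS]{BS} U. Bader and R. Sauer, \emph{Higher Kazhdan property and unitary cohomology of arithmetic groups}, arXiv:2308.06517.
\bibitem[BHV]{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.
\bibitem[BR]{BR} M. Bourdon and B. R\'emy, \emph{Non-vanishing for group $L^p$-cohomology of solvable and semisimple Lie groups}, J. \'Ec. polytech. Math. 10 (2023).
\bibitem[C1]{C1} Y. Cornulier, \emph{Dimension of asymptotic cones of Lie groups}, J. Topol. 1 (2008).
\bibitem[C2]{C2} Y. Cornulier, \emph{On the quasi-isometric classification of locally compact groups}, arXiv:1212.2229.
\bibitem[CH]{CH} Y. Cornulier and P. de la Harpe, \emph{Metric geometry of locally compact groups}, EMS, 2016.
\bibitem[CHH]{CHH} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).
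\bibitem[D]{D} T. Dymarz, \emph{Large scale geometry of certain solvable groups}, Geom. Funct. Anal. 19 (2010).
\bibitem[EF]{EF} A. Eskin and B. Farb, \emph{Quasi-flats and rigidity in higher rank symmetric spaces}, J. Amer. Math. Soc. 10 (1997).
\bibitem[EFW]{EFW} A. Eskin, D. Fisher and K. Whyte, \emph{Quasi-isometries and rigidity of solvable groups}, Pure Appl. Math. Q. 3 (2007).
\bibitem[HS]{HS} G. Hochschild and J.-P. Serre, \emph{Cohomology of Lie algebras}, Ann. of Math. 57 (1953).
\bibitem[KS]{KS} A. Katok and R. Spatzier, \emph{First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity}, Publ. Math. IH\'ES 79 (1994).
\bibitem[KL1]{KL1} B. Kleiner and B. Leeb, \emph{Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings}, Publ. Math. IH\'ES 86 (1997).
\bibitem[KL2]{KL2} B. Kleiner and B. Leeb, \emph{Groups quasi-isometric to symmetric spaces}, Comm. Anal. Geom. 9 (2001).
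\bibitem[La]{La} V. Lafforgue, \emph{Un renforcement de la propri\'et\'e (T)}, Duke Math. J. 143 (2008).
\bibitem[MSW]{MSW} L. Mosher, M. Sageev and K. Whyte, \emph{Quasi-actions on trees I. Bounded valence}, Ann. of Math. 158 (2003).
\bibitem[M]{M} G. D. Mostow, \emph{Strong rigidity of locally symmetric spaces}, Princeton University Press, 1973.
\bibitem[O]{O} OpenAI, \emph{Quasi-isometric recognition of virtually polycyclic groups}, preprint, 2026, github.com/openai/math.
\bibitem[Os]{Os} D. Osin, \emph{Exponential radicals of solvable Lie groups}, J. Algebra 248 (2002).
\bibitem[P]{P} P. Pansu, \emph{M\'etriques de Carnot-Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un}, Ann. of Math. 129 (1989).
\bibitem[Pe]{Pe} I. Peng, \emph{Coarse differentiation and quasi-isometries of a class of solvable Lie groups I, II}, Geom. Topol. 15 (2011).
\bibitem[Sa]{Sa} R. Sauer, \emph{Homological invariants and quasi-isometry}, Geom. Funct. Anal. 16 (2006).
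\bibitem[Sc]{Sc} R. Schwartz, \emph{Symmetric patterns of geodesics and automorphisms of surface groups}, Invent. Math. 128 (1997).
\bibitem[Sh]{Sh} Y. Shalom, \emph{Harmonic analysis, cohomology, and the large-scale geometry of amenable groups}, Acta Math. 192 (2004).
\end{thebibliography}

\end{document}
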